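# Termination of linear constraint loops over the rationals is decidable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that termination of single-path linear constraint loops over $\mathbb Q$ is decidable in every dimension, and is coNP-complete. The same holds over $\mathbb R$, and over $\mathbb Z$ for homogeneous loops. Strict inequalities are allowed. We also prove that the existence of a multiphase-linear ranking function, with no bound on its depth, is decidable and coNP-complete. The proofs apply Bromberger's splitting of a linear system into bounded and unbounded rows over the ordered field of rational functions in the shift operator.

## 1. Introduction

A *linear constraint loop* is a system
$$A_0x+A_1x'\ge b,\qquad A_0,A_1\in\mathbb Q^{m\times n},\quad b\in\mathbb Q^m,$$
in which some rows may be declared strict. A *run* over $D\in\{\mathbb R,\mathbb Q,\mathbb Z\}$ is an infinite sequence in $D^n$ whose consecutive pairs $(x,x')$ satisfy the system. The loop *terminates* over $D$ if it has no run over $D$. It is *homogeneous* if $b=0$.

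### Previous results

For deterministic loops with an affine update, termination was shown decidable over $\mathbb R$ by Tiwari [16]. Braverman [5] proved decidability over $\mathbb Q$, and over $\mathbb Z$ for homogeneous loops. Hosseini, Ouaknine and Worrell [12] settled the general case over $\mathbb Z$.

For constraint loops, which are nondeterministic, the question has long been open; see [4, 7, 11]. Guilmant, Lefaucheux, Ouaknine and Worrell [11] solved the case of two real variables, and Goliasova and Karimov [10] solved that case in polynomial time.

The best known result is that of Karimov, Ouaknine and Worrell [13]: termination over $\mathbb R$ is decidable for loops without strict rows. They show that a nonterminating loop has an exponential-polynomial run, and they reduce the problem to the existential theory of the reals. This gives polynomial time in fixed dimension. They state that their result does not apply to $\mathbb Q$ or $\mathbb Z$.

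A second question concerns multiphase-linear ranking functions (MΦRFs, defined in Section 6), a standard kind of termination proof. Ben-Amram and Genaim [3] decide whether a loop has one of a *given* depth, and ask whether this can be decided without a depth bound. Partial progress appears in [2]. I know of no earlier solution.

### New results

**Theorem A.** Each of the following problems is coNP-complete, and in particular decidable:

1. termination over $\mathbb Q$;
2. termination over $\mathbb R$;
3. termination over $\mathbb Z$ for loops with $b\ge0$, which include the homogeneous loops.

The upper bounds allow strict rows. The lower bounds hold without them.

**Theorem B.** For loops without strict rows, the existence of an MΦRF of arbitrary depth is coNP-complete over $\mathbb Q$ and decidable over $\mathbb Z$.

In A.1, A.3 and B, decidability itself is new. In A.2, the exact complexity and the treatment of strict rows are new. We do not settle termination over $\mathbb Z$ for general $b$. Carelli [7] connects that problem to open Collatz-type questions already for one variable.

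Exponential-polynomial runs do not suffice over $\mathbb Q$. Put $d_t=x_{t+2}+x_{t+1}-x_t$ and consider
$$0<x_{t+1}\le x_t,\qquad 0\le 2d_{t+1}\le d_t .$$
This is a loop with state $(x_t,x_{t+1},x_{t+2})$. Let $\varphi$ be the golden ratio. The sequence $\varphi^{-t}-3^{-t}$ eventually satisfies all four inequalities strictly, so perturbing a tail gives a rational run.

In any run, $f_t=x_{t+1}+\varphi x_t$ satisfies $f_{t+1}=\varphi^{-1}f_t+d_t$. Hence $\varphi^tf_t$ has a finite positive limit. A rational exponential-polynomial run would therefore have the characteristic root $\varphi^{-1}$, and so also its conjugate $-\varphi$. This is impossible, because runs are bounded.

### Method

Bromberger [6] solves an unbounded mixed-integer system in three stages.

1. He uses the homogeneous system to split the rows into bounded and unbounded ones, and discards the unbounded ones.
2. He changes variables to separate the coordinates determined by the remaining rows from the free coordinates.
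3. He uses the room in the discarded rows to round the free coordinates.

We follow this plan for the infinite system describing a run. The splitting takes place over $\mathbb R(z)$, where $z$ stands for the shift, and each ordering of this field describes a growth rate. Sweeping through the orderings gives an exponential polynomial whose slacks majorize, in an averaged sense, those of a given run (Proposition 3).

The idea of discarding rows dominated by a fast solution also appears in [13], together with a summability statement. The quantitative majorization is what lets us control Galois conjugates and then round. Our proofs do not rely on [13].

## 2. Splitting a loop

We scale the rows so that $A_0$ and $A_1$ are integral. In Sections 2–5 we may assume $b=0$:

- Over $\mathbb Q$ or $\mathbb R$, add a variable $w$ with $w'=w>0$ and replace $b$ by $bw$.
- Over $\mathbb Z$ with $b\ge0$, replace each row with $b_j>0$ by a strict homogeneous row. A large multiple of an integer run of the new loop is a run of the old one.

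Let $a_j(z)$, for $j\in[m]$, be the rows of $A(z)=A_0+zA_1$. Let $\sigma$ be the shift, $(\sigma x)_t=x_{t+1}$. The *slack* of a sequence $x$ in row $j$ is the sequence $a_j(\sigma)x$. We write $x_t$ and $x(t)$ interchangeably.

A *relation* on $J\subseteq[m]$ is a family of real polynomials $(y_j)_{j\in J}$ with $\sum y_ja_j=0$. The slacks $s_j$ of any sequence then satisfy $\sum y_j(\sigma)s_j=0$.

For a scalar sequence $s$, put
$$\rho(s)=\limsup_t|s_t|^{1/t}\in[0,\infty],\qquad \hat s(z)=\sum_{t\ge0}s_tz^{-t}.$$
Since $\widehat{\sigma s}=z(\hat s-s_0)$, for every polynomial $y$ and $|z|>\rho(s)$ we have
$$\widehat{y(\sigma)s}\,(z)=y(z)\hat s(z)+\text{a polynomial in }z.\tag{1}$$

**Modes.** For $\mu\in\mathbb C\setminus\{0\}$, a *$\mu$-mode* is a scalar or vector sequence $p(t)\mu^t$ with $p$ a polynomial. Its *base* is $\mu$ and its *order* is $\deg p+1$. The zero mode has order $0$.

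For a rational function $f$, define
$$[f]_\mu(t)=\operatorname{Res}_{z=\mu}f(z)z^t .$$
Then $[zf]_\mu=\sigma[f]_\mu$ and $[(z-\mu)^{-k-1}]_\mu=\binom tk\mu^{t-k}$. Thus every $\mu$-mode has the form $[f]_\mu$, and its order is the pole order of $f$ at $\mu$. If $f$ is real, has a pole at $r>0$, and is positive just to the right of $r$, then $[f]_r$ is eventually positive.

**Steps and chains.** A *step* on $J$ is a real vector mode $v$ with positive base such that each $a_j(\sigma)v$, $j\in J$, is zero or eventually positive. The step *removes* the rows of $J$ in which its slack is nonzero.

A *chain* is a list $v_1,\dots,v_k$ in which $v_i$ is a step on $J_{i-1}$. Here $J_0=[m]$, and $J_i$ consists of the rows of $J_{i-1}$ that $v_i$ does not remove. We always discard steps that remove nothing, so $k\le m$. Let $\lambda_i$ be the base of $v_i$. If $v_i$ removes row $j$, put
$$\lambda(j)=\lambda_i,\qquad e_j=\text{the order of }a_j(\sigma)v_i,\qquad g_j(t)=t^{e_j-1}\lambda(j)^t .$$

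The chain is *descending* if $\lambda_1>\dots>\lambda_k$. In that case $v=\sum v_i$ satisfies
$$a_j(\sigma)v=0\quad(j\in J_k),\qquad a_j(\sigma)v\sim c_jg_j\ \text{ with }c_j>0\quad(j\notin J_k).\tag{2}$$

**Orderings.** Let $\omega$ be $\infty$, or $r^+$ with $r\ge0$, or $r^-$ with $r>0$. Call $f\in\mathbb R(z)$ *positive at $\omega$* if $f(z)>0$ for all real $z$ sufficiently near $\omega$, on the indicated side. This makes $\mathbb R(z)$ an ordered field.

Farkas' lemma and linear programming duality hold over every ordered field. A feasible bounded program has a *basic* optimal solution, given by Cramer's rule.

Part (a) of the next lemma is Bromberger's splitting over this field. Part (b) quantifies how bounded the bounded rows are.

**Lemma 1.** For every $J$ and $\omega$ there is a partition $J=U\sqcup B$ with the following properties.

(a) For every $\lambda$ sufficiently near $\omega$, some step on $J$ with base $\lambda$ and order at most $1$ removes exactly $U$. There is a relation on $B$ whose entries are all positive at $\omega$.

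(b) Suppose $\omega=r^+$ with $r>0$. There is a step $v$ on $B$, with base $r$ and order at most $n$, with the following property. For each $i\in B$, let $e_i\ge0$ be the order of $a_i(\sigma)v$. Then some relation $y$ on $B$ satisfies, at $r^+$,
$$y_j\ge0\quad(j\in B),\qquad y_i\ge(z-r)^{e_i}.$$

*Proof.* (a) Let $U$ be the set of rows that are positive at some point of the cone $\{\xi\in\mathbb R(z)^n: a_j\xi\ge0\text{ for all }j\in J\}$. Adding such points gives $\xi$ with $a_j\xi>0$ on $U$ and $a_j\xi=0$ on $B=J\setminus U$. The required step is $\xi(\lambda)\lambda^t$.

For $i\in B$, Farkas' lemma writes $-a_i$ as a nonnegative combination of rows of $J$. Evaluating at $\xi$ shows that only rows of $B$ occur. Add these identities and multiply by the square of a common denominator.

(b) For $i\in B$, maximize $a_i\xi$ subject to $a_j\xi\ge-1$ for all $j\in B$. This program is feasible, and it is bounded by (a). Let $\xi^i$ be a basic optimum, with value $M_i$. The minors of $A(z)$ have degree at most $n$, so $\xi^i$ has pole order at most $n$ at $r$.

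Put $v=\sum_{i\in B}[\xi^i]_r$. Since $a_j\xi^i\ge-1$, each $[a_j\xi^i]_r$ is zero or eventually positive. Hence $v$ is a step on $B$, and $e_i$ is at least the pole order of $M_i$ at $r$.

Duality gives $\eta_j\ge0$ with $a_i+\sum_{j\in B}\eta_ja_j=0$ and $\sum\eta_j=M_i$. Each $\eta_j$ therefore has pole order at most $e_i$. Multiply the identity by $(z-r)^{e_i}h(z)$, where the polynomial $h$ clears the remaining denominators and $h(r)>1$. ∎

To *split at $\omega$* means to apply (a) to the rows not yet removed and append the resulting step to the chain.

## 3. Relations among nonnegative sequences

**Lemma 2.** Let $s_j$ be finitely many nonnegative sequences, and let $y_j$ be real polynomials with $\sum y_j(\sigma)s_j=0$.

(i) If all $y_j$ are positive at $\infty$, then all $\rho(s_j)$ are finite.

(ii) If all $y_j$ are positive at $0^+$ and all $\rho(s_j)=0$, then every $s_j$ is eventually zero.

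(iii) If all $y_j$ are positive at $r^-$ and all $\hat s_j(r)<\infty$, then all $\rho(s_j)<r$.

Part (iii) is a variant of Pringsheim's theorem.

*Proof.* Suppose the lowest nonzero coefficient of a polynomial $p$ is positive and occurs in degree $k$. For large $K$, the coefficients of $p(u)/(1-Ku)$ are zero below degree $k$ and positive from degree $k$ on. Dividing by $1-Ku$ and comparing coefficients gives:

(∗) If the $p_j$ are such polynomials, the $F_j$ are formal power series with nonnegative coefficients, and $\sum p_jF_j$ is a polynomial, then every $F_j$ has positive radius of convergence.

Put $S_j(w)=\sum_ts_j(t)w^t$ and $p_j(w)=w^dy_j(1/w)$, where $d=\max\deg y_j$. The hypothesis says that
$$\sum_jp_j(w)S_j(w)=q(w)\tag{3}$$
for a polynomial $q$.

(i) Apply (∗) to (3).

(ii) Write $y_j(z)/(1-Kz)=\sum_kc_{jk}z^k$ with $K$ large. By absolute convergence,
$$0=\sum_tK^t\sum_j(y_j(\sigma)s_j)(t)=\sum_{j,k}c_{jk}s_j(k).$$
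All terms on the right are nonnegative, and $c_{jk}>0$ for large $k$.

(iii) Replacing $s_j(t)$ by $r^{-t}s_j(t)$ and $y_j(z)$ by $y_j(rz)$, we may assume $r=1$. Then $p_j(1+u)=u^{k_j}c_j(u)$ with $c_j(0)>0$. Define
$$\alpha_{jk}=\sum_t\binom tk s_j(t)\in[0,\infty].$$
By hypothesis $\alpha_{j0}<\infty$. Whenever $\alpha_{jk}<\infty$ for all $k<\ell$, Taylor's formula for $(1+u)^t$ gives, for $-1<u<0$,
$$S_j(1+u)=\sum_{k<\ell}\alpha_{jk}u^k+u^\ell R_{j\ell}(u),\qquad R_{j\ell}(u)=\sum_{t\ge\ell}\binom t\ell\beta_t^{\,t-\ell}s_j(t),$$
with $1+u\le\beta_t\le1$. Thus $R_{j\ell}\ge0$, and $R_{j\ell}(u)\to\alpha_{j\ell}$ as $u\uparrow0$. For $\ell\ge1$ we also have $uR_{j\ell}=R_{j,\ell-1}-\alpha_{j,\ell-1}\to0$.

We claim that all $\alpha_{jk}$ are finite. Otherwise, let $L=\min\{k_j+k:\alpha_{jk}=\infty\}$. In (3), expand $S_j$ with $\ell=L-k_j$ whenever $k_j<L$. The other terms of (3) are $O(u^L)$. We obtain
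$$\sum_{j:\,k_j<L}c_j(u)R_{j,L-k_j}(u)=Q(u)/u^L+O(1)$$
for a polynomial $Q$. As $u\uparrow0$, the left side tends to $+\infty$ but is $o(1/|u|)$. No rational function behaves in this way, which proves the claim.

So $S_j(1+u)$ has the asymptotic expansion $F_j(u)=\sum_k\alpha_{jk}u^k$ as $u\uparrow0$. Then (3) yields the formal identity $\sum p_j(1+u)F_j(u)=q(1+u)$. By (∗), for some $\delta>0$,
$$\sum_ts_j(t)(1+\delta)^t=F_j(\delta)<\infty .$$
Hence $\rho(s_j)<1$. ∎

## 4. Majorizing a run by a chain

**Proposition 3.** Let $x$ be a real sequence whose slacks $s_j$ are all nonnegative. Let $\Theta\subset(0,\infty)$ be finite. There is a descending chain of steps of order at most $n$ such that:

(a) If row $j$ is never removed, then $s_j$ is eventually zero.

(b) Suppose row $j$ is removed and $\theta\in\Theta$. If $\theta>\lambda(j)$, then $\hat s_j(\theta)<\infty$. If $\theta=\lambda(j)$, then $\hat s_j(z)=O((z-\theta)^{-e_j})$ as $z\downarrow\theta$.

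*Proof.* We work in rounds, and stop if no rows remain. Let $r$ be the largest $\rho(s_j)$ among the remaining rows. We maintain the invariant that all bases used so far exceed $r$.

*Case $r=\infty$.* This occurs only in the first round. Split at $\infty$. By Lemma 2(i), the rows that remain have finite growth rates. Choose the base above these rates and above $\Theta$. Then (b) is vacuous for the removed rows.

*Case $r=0$.* Split at $0^+$, with a base below all earlier ones. The removed rows have $\rho(s_j)=0$, so (b) holds. The remaining rows satisfy (a) by Lemma 2(ii). Stop.

*Case $0<r<\infty$.* Append three steps.

First, split at $r^+$, with a base above $r$ and below all earlier ones. The removed rows have $\rho(s_j)\le r$, so (b) holds. Let $B$ be the set of remaining rows.

Second, append the step of Lemma 1(b), which has base $r$. For $i\in B$, take the relation $y$ given there. For $z$ slightly above $r$,
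$$(z-r)^{e_i}\hat s_i(z)\le\sum_{j\in B}y_j(z)\hat s_j(z),$$
and the right side is a polynomial by (1). This proves (b) for the rows that this step removes. The other rows of $B$ have $e_i=0$, so $\hat s_i(r)<\infty$ by monotone convergence.

Third, split at $r^-$. By Lemma 2(iii), the rows that remain have growth rates below $r$. Choose the base $\lambda<r$ above these rates and with $[\lambda,r)\cap\Theta=\emptyset$. The removed rows have $\hat s_j(r)<\infty$, so (b) holds.

Every round with $r>0$ removes all rows of growth rate $r$ and preserves the invariant. Hence the process ends. ∎

Combining this with (2), and taking a tail of $\sum v_i$, gives the following.

**Corollary 4.** A homogeneous loop has a real run if and only if some descending chain removes all strict rows. The steps may be taken to have order at most $n$.

Call an object *small* if its encoding length is polynomial in that of the loop. An algebraic number is encoded by its minimal polynomial and an isolating region. We use these standard facts; see [1, 14].

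- Roots of small nonzero integer polynomials are small, and so are their absolute values.
- Small numbers have absolute value at most $2^{\mathrm{poly}}$, and distinct ones are at least $2^{-\mathrm{poly}}$ apart.
- Irreducibility testing, comparison of real algebraic numbers, and arithmetic in a single field $\mathbb Q(\lambda)$ take polynomial time.

The *type* of a chain consists of the sets $J_i$ and the orders $e_j$.

**Lemma 5.** Consider a chain of steps of order at most $n$, and a finite set $\Theta$ of small positive algebraic numbers. There is a small chain of the same type in which each $v_i$ has coefficients in $\mathbb Q(\lambda_i)$. Its bases compare with each other and with $\Theta$ as the original ones do.

*Proof.* Write $v_i(t)=\lambda^t\sum_{l<n}\binom tl p_l$, and put $p_n=0$. Then
$$A(\sigma)v_i=\lambda^t\sum_{l<n}\binom tl\big(A(\lambda)p_l+\lambda A_1p_{l+1}\big).$$
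The type requires certain of these coefficients to vanish and certain others to be positive. By scaling, we can replace "positive" by "at least $1$". This gives a linear system $\Sigma_i(\lambda)$ in the $p_l$, whose entries are integer polynomials in $\lambda$ of degree at most $1$.

By Cramer's rule, feasibility of $\Sigma_i(\lambda)$ depends only on the signs of the minors of its augmented matrix. These minors are small polynomials in $\lambda$. Let $\Lambda$ consist of $0$, the elements of $\Theta$, and the real roots of all nonzero minors for all $i$.

Bases in $\Lambda$ are small, and we keep them. Move the other bases to small rationals within their components of $\mathbb R\setminus\Lambda$, preserving their order. Then take a basic solution of each $\Sigma_i(\lambda_i)$. ∎

A small chain can be checked in polynomial time, one field $\mathbb Q(\lambda_i)$ at a time. Thus nontermination over $\mathbb R$ is in NP.

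## 5. Rational and integer runs

### Determined and free coordinates

Fix $E\subseteq[m]$. An *$E$-solution* is a complex sequence with zero slack in every row of $E$. Call $x'$ a *successor* of $x$ if $(x,x')$ satisfies the rows of $E$ with equality. Let $\operatorname{Pre}(W)$ be the set of vectors having a successor in $W$.

The subspaces $\operatorname{Pre}^k(\mathbb C^n)$ decrease with $k$, and the subspaces $\operatorname{Pre}^k(0)$ increase. Both sequences stabilize by $k=n$. Put
$$V=\operatorname{Pre}^n(\mathbb C^n),\qquad N=\operatorname{Pre}^n(0),\qquad H=V/N,$$
and let $\pi:V\to H$ be the quotient map. Thus $V$ is the set of initial values of $E$-solutions, and $N$ is the set of initial values of those that are eventually zero. Both are projections of the solution spaces of small rational linear systems, so rational bases are computable in polynomial time.

The next lemma plays the role of Bromberger's change of variables and rounding. The change of variables is the controllability decomposition of linear control theory.

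**Lemma 6.** There is a small invertible rational linear map $C:H\to H$ such that $\pi(x_{t+1})=C\pi(x_t)$ for every $E$-solution $x$.

Let $x$ be a real $E$-solution with $\pi(x_0)$ rational, and let $\varepsilon_t>0$ for all $t$. Then there is a rational $E$-solution $\tilde x$ with $\|\tilde x_t-x_t\|\le\varepsilon_t$ for all $t$. If $\varepsilon_t$ is constant and $f(C)\pi(x_0)=0$ for some monic $f\in\mathbb Z[z]$, then the $\tilde x_t$ can be given a common denominator.

*Proof.* Choose a rational basis of $V$ adapted to the flag $\operatorname{Pre}^1(0)\subseteq\dots\subseteq N\subseteq V$. Send each basis vector that first appears in $\operatorname{Pre}^k(0)$ to a rational successor in $\operatorname{Pre}^{k-1}(0)$. Send the other basis vectors to rational successors in $V$. All these choices can be small. They define a linear map $F:V\to V$ with $FN\subseteq N$ and $F^nN=0$.

Let $V_0$ be the space of successors of $0$ in $V$. The $E$-solutions are exactly the sequences in $V$ with $x_{t+1}-Fx_t\in V_0$ for all $t$.

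We have $V_0\subseteq N$. Indeed, let $u\in V_0$, and let $z^d+c_1z^{d-1}+\dots+c_d$ be the characteristic polynomial of $F$. By Cayley–Hamilton, the recursion $x_0=u$, $x_{t+1}=Fx_t+c_{t+1}u$ reaches $x_d=0$.

So the map $C$ induced by $F$ satisfies $\pi(x_{t+1})=C\pi(x_t)$. It is injective because $Fv\in N$ implies $v\in\operatorname{Pre}(N)=N$.

For the rounding, write $x_0=h+u_0$ with $h\in V$ rational and $u_0\in N$ real. Put $u_t=x_t-Fx_{t-1}\in V_0$ for $t\ge1$. Then
$$x_t=F^th+\sum_{k=0}^{\min(t,n-1)}F^ku_{t-k}.$$
Each $u_t$ affects at most $n$ terms. Replace $u_0$ by a sufficiently close rational point of $N$, and each other $u_t$ by a sufficiently close rational point of $V_0$.

If $\varepsilon_t$ is constant, these approximations can share one denominator. If moreover $f(C)\pi(h)=0$, then $F^nf(F)h=0$. Since $f$ is monic and integral, all $F^th$ are integer combinations of finitely many of them. ∎

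### The criterion

Given a descending chain, let $E=J_k$ be the set of rows never removed, and define $N,H,\pi,C$ as above. Call an $E$-solution $u$ *dominated* if $a_j(\sigma)u=O(g_j)$ for all $j\notin E$. A $\mu$-mode $u$ is dominated exactly when it satisfies the linear conditions
$$\begin{aligned}&a_j(\sigma)u=0&&\text{if }j\in E\text{ or }\lambda(j)<|\mu|,\\&a_j(\sigma)u\text{ has order at most }e_j&&\text{if }\lambda(j)=|\mu|.\end{aligned}\tag{4}$$

**Theorem 7.** A homogeneous loop has a rational run if and only if there is a descending chain such that:

1. The chain removes all strict rows.
2. Each $\lambda_i$ is algebraic, and $v_i$ has coefficients in $\mathbb Q(\lambda_i)$.
3. For each $i$ and each embedding $\tau:\mathbb Q(\lambda_i)\to\mathbb C$, there is a dominated $\tau(\lambda_i)$-mode $u_{i,\tau}$ with $u_{i,\tau}(0)-\tau(v_i(0))\in N$.

The loop has an integer run if and only if the chain can also be chosen so that:

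4. All $\lambda_i\ge1$, and $v_i(0)\in N$ whenever $\lambda_i$ is not an algebraic integer.

In both cases the chain can be chosen small, with $u_{i,\tau}=\tau(\tilde u_{i,\tau})$ for small $\lambda_i$-modes $\tilde u_{i,\tau}$ over $\mathbb Q(\lambda_i)$.

*Proof of sufficiency.* Let $W\subseteq H$ be the span of all $\pi(\tau(v_i(0)))$. This spanning set is stable under Galois conjugation, so $W$ has a rational basis. For $v=\sum v_i$, the class $\pi(v(0))$ is a real point of $W$.

List the real and imaginary parts of the $u_{i,\tau}$ as $w_1,w_2,\dots$. They are dominated, and by condition 3 the classes $\pi(w_l(0))$ span the real points of $W$. By (2), for all sufficiently small reals $c_l$, the $E$-solution $x=v+\sum c_lw_l$ satisfies
$$(a_j(\sigma)x)(t)\ge\gamma g_j(t)\qquad(j\notin E,\ t\ge t_0)$$
for some $\gamma>0$ and $t_0\ge1$.

Choose the $c_l$ so that $\pi(x_0)$ is rational. Apply Lemma 6 with errors small enough to keep these slacks positive. A tail of the result is a rational run.

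Now assume condition 4. Since $v_i$ is a $\lambda_i$-mode and an $E$-solution, $\pi(\tau(v_i(0)))$ lies in the generalized $\tau(\lambda_i)$-eigenspace of $C$. It is zero unless $\lambda_i$ is an algebraic integer. Hence a monic integer polynomial in $C$ annihilates $W$. Also $g_j(t)\ge1$ for $t\ge1$, so constant errors suffice. Lemma 6 gives a run with a common denominator, and multiplying by that denominator gives an integer run.

*Proof of necessity.* Let $x$ be a rational run with slacks $s_j$. Let $E$ be the set of rows whose slack is eventually zero. It contains no strict row. After passing to a tail, $x$ is an $E$-solution.

Let $H'\subseteq H$ be the span of all $\pi(x_t)$. It is rational and $C$-invariant. Write $H'_\mu$ for its generalized eigenspaces, and set
$$\Theta=\{1\}\cup\{|\mu|:\mu\text{ is an eigenvalue of }C\}.$$

**Step 1: a real chain.** Add to the system the rows $-a_j$ for $j\in E$. Also add the rows $\pm\ell$, for finitely many integer linear forms $\ell$ that cut out $\pi^{-1}(H')$ in $\mathbb C^n$. The slack of $x$ is zero in all added rows. Apply Proposition 3 to the enlarged system.

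A row whose negative is also present can never be removed. By Proposition 3(a), all original rows outside $E$ are removed. We thus have a descending chain for the original system that leaves exactly $E$, satisfies Proposition 3(b), and has
$$\pi(v_i(0))\in H'_{\lambda_i}.\tag{5}$$

**Step 2: dominated lifts.** Let $\mu$ be an eigenvalue of $C$. We claim that every element of $H'_\mu$ equals $\pi(u(0))$ for a dominated $\mu$-mode $u$ of order at most $2n$.

Regard the scalar complex sequences as a $\mathbb C[\sigma]$-module. Let $P$ be the submodule of $\mu$-modes. Let $Z$ be the submodule of sequences $f$ with $\rho(f)\le|\mu|$ for which $\hat f(c\mu)$ stays bounded as $c\downarrow1$. The transform of a nonzero $\mu$-mode has a pole at $\mu$, so $P\cap Z=0$.

Every operator $\sigma-\nu$ is surjective on $P$. So $P$ is a divisible module over a principal ideal domain, and is therefore injective. Consequently the projection $P\oplus Z\to P$ extends to a $\mathbb C[\sigma]$-linear map $\Phi$ from all sequences to $P$. For $\nu\ne\mu$, the map $\Phi$ kills all $\nu$-modes, because $\sigma-\nu$ is injective on $P$.

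Put $u=\Phi(x)$, coordinate by coordinate. Then $a_j(\sigma)u=\Phi(s_j)$, which is zero for $j\in E$. For the other rows we use $|\hat s_j(c\mu)|\le\hat s_j(c|\mu|)$ and Proposition 3(b):

- If $\lambda(j)<|\mu|$, then $s_j\in Z$, so $\Phi(s_j)=0$.
- If $\lambda(j)=|\mu|$, then $(\sigma-\mu)^{e_j}s_j\in Z$ by (1), so $\Phi(s_j)$ has order at most $e_j$.

Thus $u$ satisfies (4). Write $\pi(x_0)=\sum_\nu h_\nu$ with $h_\nu\in H'_\nu$. Applying $\Phi$ to $\pi(x_t)=\sum_\nu C^th_\nu$ gives $\pi(u(t))=C^th_\mu$. These vectors span $H'_\mu$, so linear combinations of shifts of $u$ supply all the required lifts.

It remains to bound the order of such a lift, which we write as $u=[\xi]_\mu$. Let $\tilde A(z)$ consist of the rows $a_j$ constrained in (4), together with the rows of a constant matrix with kernel $N$. Since $e_j\le n$ and $\dim H\le n$, the mode $\tilde A(\sigma)u$ has order at most $n$. Hence $\tilde A\xi$ has pole order at most $n$ at $\mu$.

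The minors of $\tilde A$ have degree at most $n$. By Cramer's rule, the system $\tilde A\xi'=\tilde A\xi$ has a solution $\xi'$ of pole order at most $2n$. Replacing $u$ by $[\xi']_\mu$ preserves (4) and $\pi(u(0))$. This proves the claim.

**Step 3: small algebraic data.** Choose the bases as in Lemma 5, and let $\Sigma_i$ be the linear systems from its proof. Bases that are eigenvalues of $C$ do not move, and no moved base becomes an eigenvalue. The conditions (4) are unchanged for every eigenvalue $\mu$.

If $\lambda_i$ is not an eigenvalue, take $v_i$ from Lemma 5. Then $\pi(v_i(0))=0$, so $u_{i,\tau}=0$ satisfies condition 3.

Suppose $\lambda_i$ is an eigenvalue, and put $\mathbb K=\mathbb Q(\lambda_i)$. For each of the at most $n$ embeddings $\tau$, add to $\Sigma_i(\lambda_i)$ the coefficients of an unknown $\lambda_i$-mode $\tilde u_{i,\tau}$ of order at most $2n$. Require that

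- $\tilde u_{i,\tau}(0)-v_i(0)\in N$, and
- the slacks of $\tilde u_{i,\tau}$ obey the vanishing and order conditions that (4) prescribes for $\mu=\tau(\lambda_i)$.

These are homogeneous linear equations over $\mathbb K$. Applying $\tau$ to a solution over $\mathbb K$ gives condition 3.

We check that the combined system has a real solution. The space $X=\pi^{-1}(H'_{\lambda_i})$ is defined over $\mathbb K$. If $p$ is a $\mathbb K$-point of $X$, then $\pi(\tau p)\in H'_{\tau(\lambda_i)}$. By Step 2, the $\tau$-conjugate of the added equations, with $p$ in place of $v_i(0)$, is solvable over $\mathbb C$. It is therefore solvable over $\tau(\mathbb K)$. Applying $\tau^{-1}$ solves the added equations for $p$.

By linearity, they have a real solution for every real point of $X$. By (5), this includes the value $v_i(0)$ from Step 1. So the combined system is feasible over $\mathbb R$, and it has a small basic solution over $\mathbb K$.

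**Step 4: integer runs.** Suppose $x$ is integral. For $j\notin E$, the slack $s_j$ is at least $1$ infinitely often, so $\hat s_j(1)=\infty$. Proposition 3(b) gives $\lambda(j)\ge1$. Step 3 preserves this because $1\in\Theta$.

The vectors $\pi(x_t)$ generate a $C$-invariant lattice spanning $H'$. So all eigenvalues of $C$ on $H'$ are algebraic integers. If an eigenvalue $\lambda_i$ of $C$ is not an algebraic integer, then (5) gives $v_i(0)\in N$, and we add this equation to the system in Step 3. For bases that are not eigenvalues it already holds. This gives condition 4. ∎

The small certificate of Theorem 7 can be checked in polynomial time. One computes $N$, compares the numbers $\lambda_l$ and $|\tau(\lambda_i)|$, and checks linear conditions in each field $\mathbb Q(\lambda_i)$ separately. This completes the upper bounds of Theorem A.

## 6. Multiphase ranking functions

In this section $b$ is arbitrary and there are no strict rows. Steps, chains and relations still refer only to $A(z)$.

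For an affine function $f$, write $\Delta f=f(x)-f(x')$. An *MΦRF* is a tuple $(f_1,\dots,f_d)$ of rational affine functions such that every transition $(x,x')$ has an index $i$ with $f_i(x)\ge0$ and $\Delta f_j\ge1$ for all $j\le i$. Its *depth* is $d$. A loop with an MΦRF terminates.

We use two results of Ben-Amram and Genaim [3].

- A loop has an MΦRF over $\mathbb Q$ if and only if it has a *nested* one. This means that, with $f_0=0$, every transition satisfies $f_d(x)\ge0$ and $\Delta f_i+f_{i-1}(x)\ge1$ for $1\le i\le d$.
- A loop has an MΦRF over $\mathbb Z$ if and only if the integer hull of its transition polyhedron has one over $\mathbb Q$.

Integer hulls are computable, so it suffices to treat $\mathbb Q$.

**Lemma 8.** A loop has an MΦRF if and only if there is a relation $y=\sum_{i=0}^d(z-1)^i\eta_i$ on $[m]$ with all $\eta_i\in\mathbb R^m_{\ge0}$ and $y(1)^Tb>0$.

*Proof.* If the loop has no transition, both statements hold, the second by Farkas' lemma. So assume it has one. Write the loop as $A(1)x+A_1(x'-x)\ge b$. Being a relation means
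$$\eta_0^TA(1)=0,\qquad \eta_i^TA(1)=-\eta_{i-1}^TA_1\quad(1\le i\le d),\qquad \eta_d^TA_1=0.$$

Given a nested MΦRF, let $\eta_{i-1}$ be Farkas multipliers for $\Delta f_i+f_{i-1}(x)\ge1$, and let $\eta_d$ be multipliers for $f_d(x)\ge0$. They satisfy these equations and $\eta_0^Tb\ge1$.

Conversely, for fixed $d$ the conditions on $y$ form a rational linear system. So we may assume that $y$ is rational, $d\ge1$ and $\eta_0^Tb\ge1$. Then the functions $f_i(x)=\eta_i^T(A(1)x-b)+1$, for $1\le i\le d$, form a nested MΦRF. ∎

Nontermination is witnessed by a descending chain. The absence of an MΦRF is witnessed by a chain whose bases may come in any order.

**Theorem 9.** A loop has no MΦRF if and only if some chain, with all bases greater than $1$, leaves a set $J$ of rows such that the loop restricted to $J$ has a polynomial run. The steps may be taken of order at most $n$, and the polynomial run of degree at most $n$.

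*Proof.* Suppose that such a chain and a polynomial run $p$ exist, and that $y$ is as in Lemma 8. Let $T=\{j:y_j\ne0\}$. Each $y_j$ with $j\in T$ is positive on $(1,\infty)$.

Assume $T\subseteq J_{i-1}$. In the identity $\sum_{j\in T}y_j(\sigma)a_j(\sigma)v_i=0$, a summand is eventually positive if $v_i$ removes row $j$, and is zero otherwise. So $T\subseteq J_i$. By induction, $T\subseteq J$.

The operator $\sigma-1$ preserves eventually nonnegative polynomial sequences. Hence, for large $t$,
$$0\le\sum_{j\in T}y_j(\sigma)\big(a_j(\sigma)p-b_j\big)=-y(1)^Tb<0,$$
a contradiction.

For the converse, append steps of order at most $n$ and base greater than $1$ for as long as they remove rows. Let $J$ be the set of rows left. Assume that $J$ has no polynomial run of degree at most $n$. We construct a relation on $J$ as in Lemma 8.

**Local relations.** By maximality of the chain, Lemma 1 gives $U=\emptyset$ at $\infty$ and at every $r^+$ with $r\ge1$. So $J$ has a relation positive at $1^+$ and a relation positive at $\infty$.

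For $r>1$, the step in Lemma 1(b) also removes nothing, so all $e_i=0$. Adding the relations given there yields a relation with $y_j(r)>0$ for all $j\in J$.

Next, over $\mathbb R(z)$ ordered at $1^+$, minimize $\delta\ge0$ subject to $a_j\xi+\delta\ge b_j$ for $j\in J$. Take a basic optimum, so that $\xi$ has pole order at most $n$ at $1$. Duality gives $\eta\ge0$ with
$$\sum\eta_ja_j=0,\qquad\sum\eta_j\le1,\qquad\sum\eta_jb_j=\delta .$$
In particular, $\eta$ and $\delta$ have no pole at $1$.

Suppose $\delta(1)=0$, and put $p=[\xi/(z-1)]_1$. Then each sequence
$$a_j(\sigma)p-b_j=\big[(a_j\xi+\delta-b_j)/(z-1)\big]_1$$
is zero or eventually positive. A tail of $p$ is a polynomial run of degree at most $n$, contrary to our assumption. Hence $\delta(1)>0$.

Clear the denominators of $\eta$ with a polynomial whose value at $1$ is positive. Then add $z-1$ times a relation positive at $1^+$. We obtain a relation $y^0$ that is positive at $1^+$ and has $y^0(1)^Tb>0$.

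**Gluing.** This part follows the local–global method of Einsiedler, Mouat and Tuncel [9]; see also Dong [8]. By compactness there are relations $y^0,\dots,y^l$, with $l\ge1$ and $y^l$ positive at $\infty$, such that at each point of $(1,\infty)$ one of them has all entries positive.

Let $\nu_j=(z-1)^{\alpha_j}z^{\beta_j}$, with integer exponents, have the same vanishing order at $1$ as $y^0_j$ and the same degree as $y^l_j$. For a large $L$, multiply $y^k$ by $((z-1)/z)^L$ if $k\ne0$, and by $z^{-L}$ if $k\ne l$.

After this change, $y^0(1)$ is the same as before and $y^k(1)=0$ for $k\neq0$. Each $Y^k=(y^k_j/\nu_j)_{j\in J}$ extends continuously to the compact interval $[1,\infty]$. At each point of that interval, some $Y^k$ has all entries positive.

A partition of unity gives continuous functions $\phi_k\ge0$ with $\sum\phi_kY^k>0$ on $[1,\infty]$. By the Weierstrass approximation theorem, the inequality persists when the $\phi_k$ are replaced by suitable polynomials $\psi_k$ in $1/z$ that are positive on $[1,\infty]$. The Laurent polynomial vector $y=\sum\psi_ky^k$ then satisfies $\sum y_ja_j=0$, is positive on $(1,\infty)$, and has $y(1)^Tb>0$.

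The Poincaré–Pólya theorem says that if a real polynomial $q(u)$ is positive on $(0,\infty)$, then $(1+u)^Mq(u)$ has nonnegative coefficients for all large $M$. With $u=z-1$, it follows that $z^My$ satisfies Lemma 8 for large $M$. ∎

By Lemma 5 with $\Theta=\{1\}$, the chain in Theorem 9 can be taken small. The polynomial run is certified by a polynomial $p$ for which each $a_j(\sigma)p-b_j$, $j\in J$, is zero or has a positive leading coefficient. Once the degrees are fixed, this is a rational linear system, so $p$ can be taken small. Thus the absence of an MΦRF is in NP. This proves the upper bounds of Theorem B.

## 7. The lower bounds

We reduce from 3-SAT. The construction uses McCormick's linear inequalities for products, and is in the spirit of Matsui's hardness proof for multiplicative programming [15].

For a formula in $k$ Boolean variables, take loop variables $c$, $p_i$ and $q_{ij}$, with $1\le i,j\le k$. Impose
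$$c>0,\qquad q_{ii}=p_i,\qquad 0\le q_{ij}\le p_i,\qquad 0\le p_j-q_{ij}\le c-p_i,$$
$$c'=2c+\sum_j2^jp_j,\qquad p_i'=2p_i+\sum_j2^jq_{ij}.$$
Represent the literals by $p_i$ and $c-p_i$, and require the literals of each clause to sum to at least $c$. Call this homogeneous loop $\mathcal L$. Let $\mathcal L'$ be the same loop with $c\ge1$ in place of $c>0$. It has $b\ge0$ and no strict rows.

Suppose $p\in\{0,1\}^k$ satisfies the formula. Put $\lambda=2+\sum2^jp_j$. Then $\lambda^t\big(1,p,(p_ip_j)_{i,j}\big)$ is an integer run of both loops. In particular, $\mathcal L'$ has no MΦRF.

For the other direction, we show that a nonzero step on the set of all rows yields a satisfying assignment. Let $\lambda$ be its base and $w=(c,p,q)$ its leading coefficient. Then $w\ne0$ and $A(\lambda)w\ge0$. The inequalities force $c>0$, so we normalize $c=1$. With $X=\lambda-2$, the update equations give
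$$Xp_i=\sum_j2^jq_{ij},\qquad X(1-p_i)=\sum_j2^j(p_j-q_{ij}).$$

Suppose that some $p_i$ lies strictly between $0$ and $1$, and take the largest such $i$. For $j>i$ we have $p_j\in\{0,1\}$, and the inequalities force $q_{ij}=p_ip_j$. Put $T=\sum_{j>i}2^jp_j$. The first equation gives $X\ge T+2^i$. The second gives $X\le T+\sum_{j<i}2^j<T+2^i$. This is a contradiction. So $p\in\{0,1\}^k$, and $p$ satisfies every clause.

Consequently, if the formula is unsatisfiable, only the empty chain exists. By Corollary 4, $\mathcal L$ has no real run, and hence neither does $\mathcal L'$. By Theorem 9, $\mathcal L'$ then has an MΦRF.

Thus unsatisfiability is equivalent to termination of either loop over any of $\mathbb R$, $\mathbb Q$ and $\mathbb Z$. It is also equivalent to the existence of an MΦRF for $\mathcal L'$. This completes the proofs of Theorems A and B. ∎

## References

1. S. Basu, R. Pollack, M.-F. Roy. *Algorithms in Real Algebraic Geometry*, 2nd ed. Springer, 2006.
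2. A. M. Ben-Amram, J. J. Doménech, S. Genaim. Multiphase-linear ranking functions and their relation to recurrent sets. SAS 2019. arXiv:1811.07340.
3. A. M. Ben-Amram, S. Genaim. On multiphase-linear ranking functions. CAV 2017. arXiv:1703.07547.
4. A. M. Ben-Amram, S. Genaim, J. Ouaknine, J. Worrell. Termination analysis of linear-constraint programs. arXiv:2509.06752.
5. M. Braverman. Termination of integer linear programs. CAV 2006.
6. M. Bromberger. A reduction from unbounded linear mixed arithmetic problems into bounded problems. IJCAR 2018. arXiv:1804.07703.
7. M. Carelli. Loop termination and generalized Collatz sequences. arXiv:2605.15094.
8. R. Dong. Solving homogeneous linear equations over polynomial semirings. STACS 2023. arXiv:2209.13347.
9. M. Einsiedler, R. Mouat, S. Tuncel. When does a submodule of $(\mathbb R[x_1,\dots,x_k])^n$ contain a positive element? *Monatsh. Math.* 140, 2003.
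10. D. Goliasova, T. Karimov. On deciding the constraint loop problem in dimension two. arXiv:2610.40378.
11. Q. Guilmant, E. Lefaucheux, J. Ouaknine, J. Worrell. The 2-dimensional constraint loop problem is decidable. ICALP 2024. arXiv:2405.12992.
12. M. Hosseini, J. Ouaknine, J. Worrell. Termination of linear loops over the integers. ICALP 2019.
13. T. Karimov, J. Ouaknine, J. Worrell. Termination is decidable for linear constraint loops over the reals. arXiv:2612.11770.
14. A. K. Lenstra, H. W. Lenstra, L. Lovász. Factoring polynomials with rational coefficients. *Math. Ann.* 261, 1982.
15. T. Matsui. NP-hardness of linear multiplicative programming and related problems. *J. Global Optim.* 9, 1996.
16. A. Tiwari. Termination of linear programs. CAV 2004.
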